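\documentclass[10pt]{amsart}
\usepackage{amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\DeclareMathOperator{\val}{val}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\ce}[1]{\lceil #1\rceil}

\title{The classification of differential lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{06A07, 06C05, 05A17, 51E24}
\keywords{Differential poset, Littlewood decomposition, difference operator, modular lattice, affine building}

\begin{document}
\begin{abstract}
The partitions with a given $t$-core, ordered by the addition of $t$-hooks, form a $t$-differential lattice, which the Littlewood decomposition identifies with the $t$-th power of Young's lattice. We solve Stanley's problem of finding all differential lattices. Each of them is, in a unique way, a direct product of copies of Young's lattice, Fibonacci lattices, and members of three further families, built from affine buildings of type $A$, from rooted trees, and from both together. It follows that among all $t$-differential lattices the $t$-hook lattice has the fewest elements in every rank, and that it is the only one of subexponential growth.
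\end{abstract}
\maketitle

\section{Introduction}
\subsection{Goal}
The $t$-difference operator and the $t$-Plancherel measure of Dehaye, Han and Xiong \cite{DHX} rest on the fact that the addition of $t$-hooks defines a $t$-differential lattice. We determine all lattices with this property. The answer, Theorem~\ref{th:main}, is a unique factorization theorem with an explicit list of factors.

\subsection{Basic definitions}
Our lattices have a least element $0$ and finite intervals, and each element has finitely many covers. If $x\lessdot y$, we call $y$ a \emph{cover} of $x$ and $x$ a \emph{lower cover} of $y$. We write $d(x)$ for the number of lower covers of $x$, $x^*$ for the join of its covers, and $|x|$ for its rank. An \emph{ideal} is a nonempty down-set closed under joins.

A modular lattice is \emph{$t$-differential}, or differential of \emph{degree} $t$, if every element $x$ has $d(x)+t$ covers \cite{St}. Degrees add under direct products. Young's lattice $Y$ has degree $1$. The \emph{Fibonacci lattice} $Z(\rho)$ has degree $\rho$. Its elements are the words in the letters $1_1,\dots,1_\rho,2$, and the covers of $x$ are the $\rho$ words $1_cx$ and the words $2u$ with $u\lessdot x$. Thus $d(1_cx)=1$ and $d(2u)=d(u)+\rho$.

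\subsection{The Littlewood decomposition and Stanley's problem}
In a $t$-differential lattice let $e(x)$ be the number of maximal chains of $[0,x]$, and put
$$D_tg(x)=\sum_{y\gtrdot x}g(y)-g(x),\qquad G_x=\frac{e(x)}{t^{|x|}\,|x|!}.$$
Then $D_tG=0$, and $e(x)G_x$ is a probability measure on each rank \cite{St,Fo}. By the Littlewood decomposition \cite{Ma}, the partitions with a fixed $t$-core form the lattice $Y^t$. In this case the two statements are Lemma 2.1 and the $t$-Plancherel measure of \cite{DHX}.

Stanley \cite[\S6]{St} raised the classification problem in 1988. For differential posets it is not expected to have a reasonable answer \cite{St,SZ}. For lattices two cases have been settled. Stanley \cite[Proposition 5.5]{St} proved that $Y^t$ is the only distributive $t$-differential lattice. Byrnes \cite{By} proved that $Y$ and $Z(1)$ are the only $1$-differential lattices. Worley \cite{Wo} treats a class of weighted distributive lattices and surveys the known examples. The unweighted ones with a least element are the products of copies of $Y$ and Fibonacci lattices.

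\subsection{Cones, half-trees and main result}
Let $q,m\geq2$ and $[m]_q=1+q+\dots+q^{m-1}$. A \emph{cone} of type $(q,m)$ is a modular lattice $\Lambda$ in which every interval $[M,M^*]$ is a projective space of order $q$ and rank $m$. Rank $2$ means a line with $q+1$ points. Let $Y(\Lambda)$ be the set of sequences $M_1\geq M_2\geq\cdots$ in $\Lambda$ that are eventually $0$, ordered termwise. We call $M_i$ the $i$-th \emph{row}.

A \emph{height function of degree $\rho$} on a lattice is a map $h$ to $\mathbb N$ with $h(0)=0$ and $h(x\vee y)=\max(h(x),h(y))$, such that every $x$ has exactly $\rho$ covers of height $h(x)+1$ and all its other covers have height $h(x)$. The former are its \emph{raising} covers.

\smallskip
{\it Example}. Let $\mathcal O$ be a discrete valuation ring with fraction field $\mathcal K$ and residue field $\mathbb F_q$. The finite submodules of $(\mathcal K/\mathcal O)^m$ form a cone of type $(q,m)$. The length of the projection to the last coordinate is a height function of degree $q^{m-1}$.
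\smallskip

For $\rho\geq2$, the \emph{half-tree lattice} $\Theta=\Theta(\rho)$ consists of the pairs $M=(v,a)$, where $v$ is a word in $\rho$ letters and $a\in\mathbb N$. The covers of $(v,a)$ are the pairs $(vc,a)$, with $c$ a letter, and, if $v$ is nonempty, the pair $(v^-,a+1)$, where $v^-$ is $v$ without its last letter. Put $\fl M=a$ and $\ce M=a+\mathrm{length}(v)$. Let $H(\rho)$ be the set of sequences $(M_1,M_2,\dots)$ in $\Theta$ that are eventually $0$ and satisfy $\ce{M_{i+1}}\leq\fl{M_i}$.

If $L$ has a height function $h$ of degree $\rho$, put
$$\Theta\ltimes L=\{(M,y)\in\Theta\times L:\ h(y)\leq\fl M\},$$
with the height function $(M,y)\mapsto\ce M$. Now let $h$ be a height function of degree $\rho=q^{m-1}$ on a cone $\Lambda$ of type $(q,m)$. We give $Y(\Lambda)$ the height function $h(M_1)$ and define
$$H_j(\Lambda,h)=\Theta\ltimes(\Theta\ltimes\cdots(\Theta\ltimes Y(\Lambda))\cdots)\qquad(j\text{ copies of }\Theta).$$

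\begin{thm}\label{th:main}
Every differential lattice is a finite direct product of lattices from the following list.
\begin{enumerate}
\item $Y$, of degree $1$, and $Z(\rho)$ with $\rho\geq1$, of degree $\rho$.
\item $Y(\Lambda)$, with $\Lambda$ a cone of type $(q,m)$, of degree $[m]_q$.
\item $H(\rho)$ with $\rho\geq2$, of degree $\rho$.
\item $H_j(\Lambda,h)$ with $j\geq1$, $\Lambda$ a cone of type $(q,m)$ and $h$ a height function of degree $q^{m-1}$ on $\Lambda$, of degree $[m]_q$.
\end{enumerate}
These lattices are differential and directly indecomposable. Each determines its family and, up to isomorphism, its parameters. The factors of a differential lattice are unique up to order and isomorphism.
\end{thm}

Cones are classical objects in another form. By a theorem of Hirai \cite{Hi}, they correspond to locally finite thick affine buildings of type $\widetilde A_{m-1}$ with a base vertex and an ordering of the types; see the end of Section~\ref{sec:families}. For $m=2$ these buildings are regular trees.

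Like the proofs of Stanley and Byrnes, ours proceeds rank by rank. It does not use their theorems. Sections \ref{sec:atoms}--\ref{sec:building} divide the atoms into classes and determine the part of the lattice that grows from one class. Different classes can interact at arbitrarily high rank. Section~\ref{sec:proof} shows that family (4) is the only way in which they do.

\subsection{Specialization to small degrees and to rank sizes}
Families (2) and (4) begin in degree $3$. Hence Theorem~\ref{th:main} contains Byrnes's theorem and gives the following result.

\begin{cor}
There are exactly five $2$-differential lattices, namely $Y^2$, $Y\times Z(1)$, $Z(1)^2$, $Z(2)$ and $H(2)$. For every $t\geq3$ there are infinitely many $t$-differential lattices.
\end{cor}

Stanley \cite[Problem 6]{St} suggested that $Y^t$ has the smallest rank sizes among all $t$-differential posets; see also \cite{SZ}. This was recently disproved for $t\geq3$ \cite{Dai}. It is true for lattices.

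\begin{cor}\label{co:growth}
Let $L$ be a $t$-differential lattice. In every rank $L$ has at least as many elements as $Y^t$. If $L\not\cong Y^t$, its rank sizes grow exponentially.
\end{cor}

\section{Covers and lines}\label{sec:lines}
In a modular lattice, $\Gamma(x)=[x,x^*]$ is complemented. We call the covers of $x$ its \emph{points}. Two points span a \emph{line at $x$}. It consists of all points below their join $s$, which is its \emph{top}, and we denote it by $[x,s]$. A line is \emph{thick} if it has at least three points, and then its points are \emph{linked}.

By the structure theorem for complemented modular lattices \cite{Bi}, being equal or linked is an equivalence relation. Each of its classes, called a \emph{component}, is either one \emph{isolated} point or a \emph{thick} component, that is, a projective space of some order $q\geq2$ and rank $m\geq2$. The \emph{weight} of the component is $1$ in the first case and $q^{m-1}$ in the second. Let $w(x,y)$ be the weight of the component of the point $y$. The number of lines through $y$ is the number of points minus $w(x,y)$. The size of a thick component exceeds its weight by $1$ if it is a line, and by at least $3$ otherwise.

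A line is \emph{full} if it is a component or consists of two isolated points. The points of a full line with $k$ points have weight $k-1$.

For $v\leq x$, a cover of $x$ is \emph{inherited from} $v$ if it equals $x\vee v'$ for some $v'\gtrdot v$. Let $x\lessdot y$. The covers of $y$ inherited from $x$ are the tops of the lines through $y$, and they form the subspace $[y,x^*]$ of $\Gamma(y)$. The other covers of $y$ are \emph{new over} $x$, and $N(x,y)$ denotes their set. A cover $y$ is a \emph{singleton} if $d(y)=1$. We use three facts constantly.

\smallskip
\noindent(F1) \emph{A cover $z$ of $x$ inherited from two lower covers $u\neq u'$ is inherited from $u\wedge u'$.} Indeed, if $z=x\vee p=x\vee p'$ with $p\gtrdot u$ and $p'\gtrdot u'$, then $p\wedge p'$ covers $u\wedge u'$ and is not below $x$.

\smallskip
\noindent(F2) The components of $[y,x^*]$ are a copy of each component of $\Gamma(x)$ not containing $y$ and, if $y$ lies in a thick component $C$ of order $q$, the quotient $C/y$, of weight $w(x,y)/q$. They lie in distinct components of $\Gamma(y)$. One of them \emph{grows at} $y$ if the component containing it is larger. Its weight is then at least doubled, and if it is thick its order is unchanged.

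A component of $\Gamma(y)$ of weight $w$ that contains a new point contains at least $w$ new points. It contains at least $w+w/q$ of them if it has order $q$ and its inherited points have codimension at least two. So growth takes at least two new points, and growth of a line with $k\geq3$ points takes at least $(k-1)^2$.

\smallskip
\noindent(F3) A line at $x$ is \emph{primitive} if no two of its points are inherited from the same lower cover. If $s\in\Gamma(x)$ has a lower cover $c\not\geq x$, then all points below $s$ are inherited from $c\wedge x$. So if $[x,s]$ contains a primitive line, all lower covers of $s$ are above $x$. In particular, the top of a primitive line with $k$ points has exactly $k$ lower covers.

\smallskip
For the rest of this section the lattice is $t$-differential. Counting the covers of $y\gtrdot x$ gives
\begin{equation}\label{eq:edge}
|N(x,y)|=w(x,y)+d(y)-d(x).
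\end{equation}

\begin{lem}\label{le:line}
Let $\ell=[x,s]$ be a thick or full line with $q+1$ points, each of weight $w$. For $p\in\ell$, let $B_p$ be the number of lines at $p$ through $s$ that meet $N(x,p)$. Let $F$ be the number of covers of $s$ inherited from no point of $\ell$. Then
\begin{gather}
B_p=|N(x,p)|-w(p,s)+w/q,\qquad w(p,s)\leq\max(w/q,|N(x,p)|),\label{eq:B}\\
\sum_{p\in\ell}B_p+F=d(s)-d(x)+w+w/q,\label{eq:sumB}\\
\sum_{p\in\ell}w(p,s)\geq(q+1)w+\sum_{p\in\ell}d(p)-q\,d(x)-d(s).\label{eq:sumw}
\end{gather}
If $\ell$ is full and primitive with $k$ points, then $F$ is the number of singleton covers of $s$, and
\begin{equation}\label{eq:full}
\sum_{p\in\ell}B_p+F=2k-d(x).
\end{equation}
\end{lem}
\begin{proof}
There are $d(p)+t-w(p,s)$ lines at $p$ through $s$, and $A=d(x)+t-w-w/q$ of them lie in $[p,x^*]$. With \eqref{eq:edge} and (F2) this gives \eqref{eq:B}. The tops of these $A$ lines are the covers of $s$ inherited from $x$. By (F1), the tops of the other lines are distinct for distinct $p$. Hence $d(s)+t=A+\sum B_p+F$, and the rest follows.
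\end{proof}

Note that $B_p\geq1$ if $N(x,p)\neq\emptyset$, and that $B_p=1$ exactly when $\{s\}\cup N(x,p)$ is a line.

\begin{lem}\label{le:square}
Let $y,y'$ be distinct unlinked covers of $x$. Put $g(y,y')=w(y,y\vee y')-w(x,y')$, the amount by which the component of $y'$ grows at $y$. Then
\begin{equation}\label{eq:square}
g(y,y')+g(y',y)\geq d(y)+d(y')-d(x)-d(y\vee y').
\end{equation}
\end{lem}
\begin{proof}
Exactly $|N(x,y')|-g(y',y)$ lines at $y'$ through $y\vee y'$ meet $N(x,y')$. By (F1) their tops lie in $N(y,y\vee y')$. Now apply \eqref{eq:edge} to both sets.
\end{proof}

\begin{lem}\label{le:transport}
Let $\ell=[z,S]$ be a primitive thick line. Let $e$ be a point in another component, with $N(z,e)=\emptyset$, and write $\bar y=y\vee e$. Suppose that the component of $e$ grows at no point of $\ell$, and that $S$ has at most one singleton cover. For $y\in\ell$, let $n_y$ be the number of lines at $\bar y$ through $\bar S$ that meet $N(y,\bar y)$. Then $w(S,\bar S)=w(z,e)$ and
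$$\sum_{y\in\ell}n_y\leq|N(S,\bar S)|=w(z,e)+1.$$
\end{lem}
\begin{proof}
The point $\bar S$ is inherited from every $y\in\ell$. So the copy of the component of $e$ could grow at $S$ only by singletons, and two would be needed. By (F3), $d(\bar S)=d(S)+1$, which gives $|N(S,\bar S)|$. As in Lemma~\ref{le:square}, the tops of the lines counted by $n_y$ lie in $N(S,\bar S)$. A top arising from two points $y$ would be inherited from $e$ by (F1), hence from $z$, hence from $S$. This is impossible.
\end{proof}

\section{The four families}\label{sec:families}
The \emph{socle} of an interval is the join of its atoms. By modularity, the length of the socle of $[0,x\vee y]$ is at most the sum of the lengths of the socles of $[0,x]$ and $[x\wedge y,y]$. The next lemma is a case of a theorem of Regonati \cite{Re}; we include a proof.

\begin{lem}\label{le:balanced}
Every interval of a cone has as many atoms as coatoms.
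\end{lem}
\begin{proof}
For $u\lessdot x$, the subspace $[x,u^*]$ is a hyperplane of $\Gamma(x)$, so it meets every line. Hence no interval of length three has one atom and several coatoms. If $[v,x]$ is a line, then by (F1) its $q+1$ points give all the hyperplanes through $[x,v^*]$, and these cover $\Gamma(x)$. Hence no interval of length three has several atoms and one coatom.

It follows that $[M,J]$ is a chain for every join-irreducible $J$ of an interval $[M,N]$. If the meet of the coatoms has corank $g$, then $N$ is a join of $g$ join-irreducibles. So the socle has length at most $g$, and by duality exactly $g$. Thus the atoms and the coatoms are both $[g]_q$ in number.
\end{proof}

\begin{prop}\label{pr:families}
The lattices $Y(\Lambda)$, $H(\rho)$ and $H_j(\Lambda,h)$ are differential, with the stated degrees. If $L$ is $t$-differential, so is $\Theta\ltimes L$.
\end{prop}
\begin{proof}
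The lattice $\Theta$ is modular, being a principal filter in the modular lattice attached in \cite[\S3]{Hi} to the tree of words. Put $o_a=(\emptyset,a)$. Then $o_a\leq M$ if and only if $a\leq\fl M$, and $M\leq o_a$ if and only if $\ce M\leq a$. So $\fl{\cdot}$ preserves meets and $\ce{\cdot}$ is a height function of degree $\rho$.

Hence each of our posets is a sublattice of a product of modular lattices. If $x<y$, we can raise the first coordinate in which they differ by one step. So covers change one coordinate by a cover, and it remains to count them.

In $Y(\Lambda)$, the first row gives $[m]_q$ covers. The covers in row $i+1$ are the atoms of $[M_{i+1},M_i]$, and the lower covers in row $i$ are its coatoms. Lemma~\ref{le:balanced} applies.

Let $\val(M)$ be the number of covers of $M=(v,a)$ in $\Theta$. It is $\rho$ if $v$ is empty and $\rho+1$ otherwise. For $b\leq a$, the number of lower covers $M'$ with $\fl{M'}\geq b$ is
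\begin{equation}\label{eq:lower}
\val(M)-\rho\,\delta_{a,b}.
\end{equation}
In $\Theta\ltimes L$, the constraint at $(M,y)$ excludes $\rho\,\delta_{a,h(y)}$ covers of $y$, and the two corrections cancel. In $H(\rho)$ the corrections telescope to $\rho$, since $M_i=0$ for large $i$.
\end{proof}

We now explain the link with buildings, which is not used in the proofs. In a cone, $x\mapsto x^*$ preserves covers and meets, and raises the rank by $m$. It is therefore injective. By counting covers, it is an isomorphism onto the filter above $0^*$. In the direct limit it becomes an automorphism, so the limit is a \emph{uniform modular lattice} in the sense of \cite{Hi}, with the cone as a principal filter. Hirai proves that uniform modular lattices are equivalent to affine buildings of type $A$. The exotic $\widetilde A_2$-buildings of Ronan \cite{Ro} thus also give differential lattices.

\section{Classes of atoms}\label{sec:atoms}
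From now on $L$ is a $t$-differential lattice. Its atoms are the points of $\Gamma(0)$.

By \eqref{eq:edge}, an isolated atom $a$ has two singleton covers $a',a''$. By (F2), either both are isolated, or $\{a\vee b,a',a''\}$ is a component for some isolated atom $b$. In the second case we write $a\to b$. The line spanned by $a'$ and $a''$ has at most three points, and this has the following consequence.

\smallskip
\noindent(F4) \emph{Let $b$ be an isolated atom, $x\wedge(b'\vee b'')=0$ and $|N(x,x\vee b)|=3$. Then no line at $x\vee b$ contains all of $N(x,x\vee b)$ and a fourth point.} Indeed, $x\vee b'$ and $x\vee b''$ lie in this set and span a copy of $[b,b'\vee b'']$.

\begin{lem}\label{le:pair}
If $a\to b$, then $b\to a$.
\end{lem}
\begin{proof}
We write joins as products. First, $a\to b$ and $c\to b$ cannot both hold with $c\neq a$. Otherwise the point $abc$ of $\Gamma(ac)$ lies on copies of the thick lines at $a$ and at $c$. The first of these then grows, which takes four new points, whereas $|N(a,ac)|=2$.

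Suppose that $a\to b$ and $b\not\to a$. Put $f=ab$, and let $s$ be the top of the thick line at $a$. Then $d(s)=3$ and $d(f)=d(fb')=d(fb'')=2$. By \eqref{eq:edge},
$$N(a,f)=\{fb',fb'',p\},\qquad N(b,f)=\{s,p\},$$
where $p$ is a singleton. If $s$ is not linked to $fb'$, then \eqref{eq:square} gives
\begin{equation}\label{eq:pair}
g(s,fb')+g(fb',s)\geq1.
\end{equation}
The same holds for $b''$.

{\bf Case (i)}: $b\to c$ for some $c\neq a$. Then $c\not\to b$. Let $s_b$ be the top of the thick line at $b$. By \eqref{eq:sumw}, the weights of $s_b$ at $bc,b',b''$ have sum at least $5$. The first is at most $2$ by (F4), so we may assume that $w(b',s_b)=2$.

At $f$, the line $\{fc,fb',fb''\}$ is a component, and $s$ is not linked to $fc$. So $s$ is isolated and $|N(f,s)|=2$, whence $g(s,fb')=0$. The two points of $N(f,fb')$ are linked to $fs_b$, because $w(b',s_b)=2$. So $g(fb',s)=0$, contrary to \eqref{eq:pair}.

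{\bf Case (ii)}: $b'$ and $b''$ are isolated. A thick line through $fb'$ or $fb''$ must contain $s$ and $p$. So we may assume that $fb''$ is isolated. Since $|N(f,fb'')|=1$, \eqref{eq:pair} shows that $fb''$ grows at $s$.

If $fb'$ is isolated too, then so is $s$. Both $fb'$ and $fb''$ grow at $s$, although $|N(f,s)|=2$. Otherwise $\{s,p,fb'\}$ is a component, with top $S$, and $fb''$ takes two of the three points of $N(f,s)$. Then the weights of $S$ at $s,p,fb'$ are at most $1,1,2$, while \eqref{eq:sumw} requires a sum of at least $5$.
\end{proof}

The \emph{classes} of atoms are the thick components of $\Gamma(0)$, the pairs $\{a,b\}$ with $a\to b$, and the remaining isolated atoms. Fix a class $K$ and put $\rho=|K|$. Let $P=P_K$ be the set of elements that are above no atom outside $K$.

An element $x\in P$ has $t-\rho$ \emph{foreign} covers $x\vee b$, with $b$ an atom outside $K$. They form a subspace and are inherited from every lower cover. The other $d(x)+\rho$ covers lie in $P$. They are the \emph{home} covers, and $\Omega(x)$ denotes their set. If no home cover is linked to a foreign one at the lower covers of $x$, then at $x$ only singletons can be linked to foreign covers. A component containing both kinds of covers then has at least as many singletons as its weight.

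\begin{lem}\label{le:extend}
Let $Q$ be a $\rho$-differential lattice, and let $P$ and $Q$ be identified in ranks at most $n$. Suppose that at every element of rank $n-1$, any two home covers span the same set of points in $L$ as in $Q$. Then the identification extends to rank $n+1$. If this goes on for all $n$, then $P$ is an ideal isomorphic to $Q$.
\end{lem}
\begin{proof}
Let $y,y'$ be home covers of $x$, with $|x|=n-1$. Their line has no foreign point, so $y\vee y'\in P$. The lower covers of $y\vee y'$ are the points of this line and the elements $y''$ of rank $n$ such that $y''\wedge y$ and $y''\wedge y'$ are distinct of rank $n-1$. So the elements of rank $n+1$ that are not singletons correspond. The numbers of singletons then agree by the differential condition. Finally, a down-set of a modular lattice is an ideal if it contains the join of any two of its elements that have a common lower cover.
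\end{proof}

\begin{lem}\label{le:singleton}
Let $\rho\geq2$ and $u\in P$. Suppose that $\Omega(u)$ is a primitive full line with $k\geq3$ points and top $s$, and let $x\in\Omega(u)$ be a singleton. Then $\Omega(x)$ consists of $s$ and $\rho$ singletons, and one of the following holds.
\begin{enumerate}
\item[(i)] $\Omega(x)$ is a full line.
\item[(ii)] $u=0$, the point $s$ and $\rho-1$ of the singletons form a full line, and the last singleton is isolated.
\end{enumerate}
In both cases, the home covers of $s$ inherited from $x$ have weight at least $k-1$.
\end{lem}
\begin{proof}
We have $d(s)=k=d(u)+\rho$. Let $C$ be the component of $s$ at $x$, and $w$ its weight. It has no foreign point. By \eqref{eq:edge}, $|N(x,s)|=w+k-1$, and $|N(x,p)|=w(x,p)$ for each singleton $p$.

{\bf Step 1}. \emph{A component $C'\neq C$ of weight $w'$ that contains a singleton grows at $s$ to weight at least $w'+k-2$.} By \eqref{eq:square}, it suffices to find a singleton $p\in C'$ at which $C$ does not grow. This is clear if $C'$ is a point.

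Otherwise take a line $[x,s']$ in $C'$ through a singleton, with $q'+1$ points. It is primitive and has at most one foreign point $f$, for which $w(f,s')\leq w'+1$. If $C$ grows at each singleton $p$ of this line, then $w(p,s')\leq\max(w'/q',w'-2)$. Now \eqref{eq:sumw} can hold only if $f$ exists, $w'=2$ and $w(f,s')=3$. In that case $f=x\vee b$ with $b$ isolated, and $x\wedge(b'\vee b'')=0$ by Lemma~\ref{le:pair}. This contradicts (F4).

{\bf Step 2}. Suppose that $C$ is thick, of order $q$, and let $[x,S]$ be a line in $C$ through $s$. Since $w(p,S)\leq w$ at its singletons, \eqref{eq:sumw} gives
$$w(s,S)\geq w+k-1-q.$$
If $C$ is not a line, then $k\geq\rho\geq w+q$, so $w(s,S)>w$. Thus $C/s$ grows by at least two dimensions. This takes at least $w(s,S)+w>w+k-1$ new points, which is too many.

So $C$ is a line, $w=q$ and $w(s,S)\geq k-1$. At most $q$ points of $N(x,s)$ are left for other components. If $C$ misses a singleton, Step 1 gives $w'+k-2\leq q\leq\rho-1$. Hence $k=\rho$, $q=\rho-1$ and $w'=1$, which is (ii).

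{\bf Step 3}. Suppose that $C=\{s\}$, so that $|N(x,s)|=k$. By Step 1 all singletons lie in one component $C'$, since $2(k-1)>k$. Moreover $w'=2$, and $C'$ grows at $s$ to a plane of order $2$ that contains all of $N(x,s)$. Hence $k=4$.

Take distinct $y,y'\in\Omega(u)\setminus\{x\}$. The sets $N(u,y)$ and $N(u,y')$ are nonempty, so $N(x,s)$ contains points $z,z'$ inherited from $y,y'$ respectively. By (F1), their line $[s,T]$ is primitive. Its third point is inherited from $x$. So each of its three points $p$ has $|N(s,p)|=d(p)\geq2$, and $w(p,T)\leq d(p)$ by \eqref{eq:B}. But \eqref{eq:sumw} gives $\sum w(p,T)\geq\sum d(p)+1$.
\end{proof}

\begin{lem}\label{le:types}
Let $K$ be a line with $\rho\geq3$ points and top $s$. Then either every $a\in K$ satisfies Lemma~\ref{le:singleton}(i), or every $a\in K$ satisfies Lemma~\ref{le:singleton}(ii). In the second case, let $z_a$ be the top of the thick line through $s$ at $a$, and let $c_a$ be the isolated singleton cover of $a$. Then $\{z_a\}_{a\in K}$ and $\{s\vee c_a\}_{a\in K}$ are full lines at $s$.
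\end{lem}
\begin{proof}
Define $z_b$ in the same way for every $b\in K$. Then $d(z_b)=\rho+1$ in case (i), and $d(z_b)=\rho$ in case (ii). Suppose that $a$ satisfies (ii). The points $z_a$ and $s\vee c_a$ lie in distinct components of weight at least $\rho-1$ without foreign points. Since $|\Omega(s)|=2\rho$, these are two lines with $\rho$ points that partition $\Omega(s)$.

Every $y\in\Omega(s)$ has $|N(s,y)|=d(y)-1\leq\rho<(\rho-1)^2$, so neither line grows at a point of the other. By \eqref{eq:square}, $d(y)+d(y')\leq\rho+2$ whenever $y$ and $y'$ lie on different lines and are not inherited from the same atom. So the $z_b$ form one of the lines. Comparing $z_b$ with $s\vee c_a$ gives $d(z_b)=\rho$.
\end{proof}

We say that $K$ is of \emph{Fibonacci type} if $\Omega(a)$ is a full line for each $a\in K$, and of \emph{building type} otherwise. A class of building type is thus a projective space of rank at least three, or a line as in the second case of Lemma~\ref{le:types}.

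\section{Classes of Fibonacci type}\label{sec:fib}
\begin{prop}\label{pr:fib}
Let $K$ be of Fibonacci type. Then one of the following holds.
\begin{enumerate}
\item[(i)] $P$ is an ideal isomorphic to $Z(\rho)$, or $\rho=1$ and $P$ is an ideal isomorphic to $Y$.
\item[(ii)] $\rho\geq2$ and $P$ contains an ideal $\Theta\cong\Theta(\rho)$. For every $M\in\Theta$, the covers of $M$ in $\Theta$ form a full line of $L$.
\end{enumerate}
\end{prop}

In case (ii) we call $K$ a \emph{half-tree class}.

Call $x\in P$ \emph{regular} if $\Omega(x)$ is a full line or a single point. Elements of rank at most $1$ are regular. If all elements are regular, then $P\cong Z(\rho)$ by Lemma~\ref{le:extend}.

Otherwise let $x$ be an irregular element of least rank, and put $d=d(x)$. We use the notation of $Z(\rho)$ up to rank $|x|+1$. The set $\Omega(x)$ consists of $\rho$ singletons and the $d$ points $2u$ with $u\lessdot x$. The latter are not linked to foreign covers. A line through two home covers is primitive.

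We have $d\geq2$. For $\rho\geq2$ this follows from Lemma~\ref{le:singleton}. For $\rho=1$, an element with $d=1$ other than the atom has only two home covers, one of them a singleton, and so is regular. Thus $x=2v$ for some $v$, and $d=d(v)+\rho$.

For $u\lessdot x$, formulas \eqref{eq:B} and \eqref{eq:full} for the line $\Omega(u)$ give
\begin{equation}\label{eq:deficit}
\sum_{y\in\Omega(u)}(B_y-1)\leq\rho,\qquad B_y=d(y)+\rho-w(y,2u)\geq1.
\end{equation}
So $w(x,2u)\geq d-1$. By \eqref{eq:edge}, the singletons also have weight at least $d-1$.

\begin{lem}\label{le:noplane}
$\Omega(x)$ is not a component.
\end{lem}
\begin{proof}
Otherwise it is a projective space of order $q$ and weight $w\geq q^2$, since $x$ is irregular. Each point lies on $b=d+\rho-w$ lines within it, and $w/q<b\leq\rho+1$. In particular $\rho\geq2$. By induction on the word $v$, some cover $u_0$ of $v$ in $Z(\rho)$ has $d(u_0)>d(v)$. Then $d(2u_0)>d$.

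Put $c=w+1-d$. For a line in $\Omega(x)$, \eqref{eq:sumB} gives
$$\sum B_p\leq q+c+w/q.$$
A singleton $p$ has $|N(x,p)|=c<w$, so $B_p=c$. A point $2u$ has $|N(x,2u)|=d(2u)+\rho-b\geq\rho\geq w/q$. By (F2) and \eqref{eq:B}, it has $B_{2u}\geq w/q$, whether or not there is growth. Likewise $B_{2u_0}>w/q$, because $|N(x,2u_0)|>w$.

Hence no line contains $2u_0$, another point $2u$ and a singleton. The line through $2u_0$ and a singleton therefore has $q$ singletons, and this gives $c\leq1$. The line through $2u_0$ and another point $2u$ has no singleton, and this gives $w\leq q$, a contradiction.
\end{proof}

If $d\geq3$, a component containing some $2u$ has at least $d$ home points. Any other component meeting $\Omega(x)$ has at least $d-1$ home points. So $d+\rho\geq2d-1$ by Lemma~\ref{le:noplane}, that is, $d(v)\leq1$. If $d=2$, then either $\rho=2$ and $v=0$, or $\rho=1$ and the three home covers are isolated. Thus there are two cases.
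\begin{enumerate}
\item[(a)] $\rho\geq2$ and $x=2$.
\item[(b)] $d=\rho+1$, the points $2u$ form a full line, and the singletons have weight $\rho$.
\end{enumerate}

\begin{lem}\label{le:casea}
In case (a), the points $2a$ with $a\in K$ form a full line.
\end{lem}
\begin{proof}
We first show that otherwise these points and one singleton form a full line.

Let $\rho\geq3$. If the points $2a$ lie in two components, both are lines with $\rho$ points. Neither grows at a point $2a$, since $|N(x,2a)|=\rho$. This contradicts \eqref{eq:square}, as $d(2a)=\rho+1$. So they lie in one component. It has weight at least $\rho-1$ and at most $\rho+1$ points, so it is a line.

Let $\rho=2$ and $K=\{a,b\}$. The only other possibility is that $2a$ and the two singletons form a line $[x,s]$, while $2b$ is isolated. Since $|N(x,2b)|=2$, \eqref{eq:square} gives $g(2a,2b)\geq2$. This uses all three points of $N(x,2a)$. Then $s$ has weight $1$ at each point of the line, contrary to \eqref{eq:sumw}.

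So suppose that $[x,s]$ is a full line formed by the points $2a$ and one singleton. A singleton $p$ off this line has weight $\rho-1$. By \eqref{eq:full} the line has $\sum B\leq\rho+2$, so $B_z=1$ for some $z=2a$. Hence $\ell=\{s\}\cup N(x,z)$ is a full line $[z,S]$ with $\rho+2$ points.

The lower covers $y\neq x$ of $z$ are regular by Lemma~\ref{le:singleton}. So $\ell$ consists of $s$, the $\rho$ points $2y$ and a singleton $\sigma$, and it is primitive. For $y'\in\ell$ we have $|N(z,y')|=d(y')$. This is $1$ for $y'=\sigma$ and $\rho+1$ otherwise. By \eqref{eq:full}, $\sum B_{y'}+F=\rho+3$. So $B_{y'}\leq2$ and $F\leq1$.

Put $e=z\vee p$. It has weight $\rho-1$, and $N(z,e)=\emptyset$. Its component grows at no $y'\in\ell$, because $B_{y'}\leq2$ and $|N(z,y')|\neq2$. So Lemma~\ref{le:transport} gives $n_s+n_\sigma\leq\rho$.

On the other hand $|N(s,\bar s)|=|N(\sigma,\bar\sigma)|=\rho$, so $n_\sigma\geq1$. Since $B_s\leq2$, we have $w(s,S)\geq\rho$. The component of $S$ would thus need at least $2\rho$ new points to grow at $\bar s$. So $n_s=\rho$, a contradiction.
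\end{proof}

\begin{lem}\label{le:caseb}
In case (b), $\rho=1$ and $x=21$.
\end{lem}
\begin{proof}
Let $p$ be a singleton cover of $x$. Then $N(x,p)=\emptyset$. Let $W$ be the top of the line of the points $2u$. By \eqref{eq:full} each $B_{2u}$ equals $1$, so the component of $p$ does not grow at $2u$. Now \eqref{eq:square} gives $d(u)\leq2$ for every $u\lessdot x$.

Suppose that $d(u)=2$, and put $z=2u$. Then $\ell=\{W\}\cup N(x,z)$ is a full line $[z,S]$ with $\rho+2=d(z)$ points. In \eqref{eq:deficit} we have $B_x-1=\rho$. So every other $y\in\Omega(u)$ is regular, the points of $N(x,z)$ are the tops $2y$, and $\ell$ is primitive. By \eqref{eq:edge} and \eqref{eq:full}, $\ell$ has $F=0$ and all $B=1$. The point $e=z\vee p$ has $N(z,e)=\emptyset$. Applying \eqref{eq:square} to $2y$ and $e$, we get $d(y)\leq2$.

These conditions leave few words. If $\rho\geq2$, then $v=1_cv'$, and $u=2v'$ forces $\rho=2$ and $u=2$. Then $y=21_{c'}$ with $c'\neq c$ has $d(y)=3$, a contradiction.

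Let $\rho=1$. Then $v=2$, or $v=1v'$ with $d(v')\leq1$. If $v'$ has a lower cover $v''$, take $u=2v'$ and $y=22v''$ to get $v''=0$. So $x$ is $21$, $22$ or $211$.

It remains to exclude $x=22$ and $x=211$. Take $u=21$, and let $z'=2\,1v$ be the other point of the form $2u'$. Then $W=z\vee z'$, $d(W)=d(z')=2$ and $d(S)=3$. The line $\ell$ contains $z_1=2\,121$, with $d(z_1)=2$. Write $\bar y=y\vee p$.

The set $N(z,W)$ is a single point $V$, which is inherited from $z'$. So $S$ and $V$ are isolated at $W$, and they span a primitive line. By \eqref{eq:square}, their two growths add up to at least $d(V)-1$. Since $|N(W,V)|=d(V)-1\geq1$, the point $V$ must grow at $S$. Hence
\begin{equation}\label{eq:V}
\text{both points of $N(W,S)$ are linked to $S\vee V$.}
\end{equation}

We have $|N(W,\bar W)|=2$ and $|N(z_1,\bar z_1)|=1$. Lemma~\ref{le:transport} shows that $\bar S$ is isolated at $S$, that $|N(S,\bar S)|=2$, and that $n_W=1$. So $\{\bar S\}\cup N(W,\bar W)$ is a full line $[\bar W,T]$ with three points, and $T\in N(S,\bar S)$.

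This line is primitive, because $\bar S$ is its only point inherited from $W$ or from $\bar z$, and $\bar S$ is not inherited from $\bar z'$. As $N(z',\bar z')\neq\emptyset$, one of its other points is inherited from $\bar z'$. That point has $B\geq1$ by \eqref{eq:edge}. Since $d(\bar W)=3$, \eqref{eq:full} gives $B_{\bar S}\leq2$.

But $|N(\bar W,\bar S)|=3$, so $T$ lies on a thick line at $\bar S$. The other points of this line are new over $\bar W$. One of them is inherited from $S$, since $|N(S,\bar S)|=2$. It therefore equals $\bar S\vee y$ with $y\in N(W,S)$. By \eqref{eq:V}, $T$ is linked to $\bar S\vee V$. This contradicts (F2), as these are distinct points inherited from $\bar W$ and $[\bar W,T]$ is a full line.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:fib}]
Suppose that (b) holds. Then $P$ agrees with $Y$ up to rank $4$, and the home covers of $21$ are isolated. We apply Lemma~\ref{le:extend} with $Q=Y$. A first thick line through a home cover is primitive. So it requires two singleton covers, or three home covers no two of which are inherited from the same lower cover.

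In $Y$, only the partition $(1)$ has two singleton covers. An addable box fails to be inherited after the removal of a corner only if it shares an edge with that corner. So in the second situation every corner shares an edge with two of the three boxes, and the partition is $(2,1)$. At both partitions the home covers are known to be isolated. Hence $P\cong Y$.

Suppose that (a) holds. We construct $\Theta$ rank by rank, together with a primitive full line $R(M)$ at each $M\in\Theta$. Its points will be the tops $u^\sharp$ of the lines $R(u)$ with $u\lessdot M$, together with $\rho$ singletons if $\fl M=0$. These are the covers of $M$ in $\Theta(\rho)$, and by (F3) they have no further lower covers in $L$.

If $\fl M=0$, take $R(M)=\Omega(M)$, by Lemma~\ref{le:singleton}. If $M=o_1$, use Lemma~\ref{le:casea}. Otherwise $M$ has a lower cover $u$ with $\fl u\geq1$. Then $R(u)$ has $d(u)$ points, and each point $y$ has $|N(u,y)|=d(y)-1\geq1$. So \eqref{eq:full} gives $B_M=1$.

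Hence $\{u^\sharp\}\cup N(u,M)$ is a line. It has $d(M)$ points, so it consists of all the tops $u'^\sharp$ with $u'\lessdot M$. No other cover of $M$ is linked to $u^\sharp$, so the line is full if it is thick. If it has two points, then $M=o_a$ with $a\geq2$. The argument then applies to both lower covers, and both points are isolated.
\end{proof}

\section{Classes of building type}\label{sec:building}
Let $K$ be of building type, of order $q$, rank $m$ and weight $w=q^{m-1}$.

\begin{lem}\label{le:cone}
$P$ contains an ideal $\Lambda\supset K$ which is a cone of type $(q,m)$. For every $M\in\Lambda$, the covers of $M$ in $\Lambda$ form a component $R(M)$ of $\Gamma(M)$.
\end{lem}
\begin{proof}
Put $R(0)=K$. For $p\in R(u)$, we shall put $p$ in $\Lambda$ and define $R(p)$ as the component containing $R(u)/p$. We must show, by induction on the rank, that $R(p)$ has order $q$ and rank $m$ and does not depend on $u$.

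The resulting set is then a down-set, and hence an ideal. Indeed, let $u'$ be another lower cover of $p$, and put $v=u\wedge u'$. Then $p$ is inherited from $v$, so it lies in $R(v)/u$ by (F2). Thus $u'\in R(v)$ and $p\in R(u')$.

Consider a line $[u,s]$ in $R(u)$. For $v\lessdot u$, the points of $R(u)$ inherited from $v$ form a hyperplane. Suppose that $\alpha$ of these hyperplanes meet the line in one point and that $\beta$ contain it. Then
$$d(u)=\alpha+\beta,\qquad \sum_pd(p)=q+1+q\alpha+q(q+1)\beta,\qquad d(s)=q+1+q^2\beta.$$
So \eqref{eq:sumw} reads $\sum_pw(p,s)\geq(q+1)w$. If $w(p,s)\leq w$ for all $p$, then equality holds for all $p$.

Let $m\geq3$. We have $d(p)=[i]_q$ for some $i\leq m$, and $d(u)\geq[i-1]_q$. So $|N(u,p)|\leq2w$, and $R(u)/p$ grows by at most one dimension. Hence $w(p,s)=w$, and $R(p)$ has order $q$ and rank $m$. For two lower covers $u,u'$, both candidates for $R(p)$ contain the nonempty quotient of $R(u\wedge u')$. So they coincide.

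Let $m=2$, and write $v^\sharp$ for the top of $R(v)$. Lemma~\ref{le:types} gives the claim for the atoms and for $0^\sharp$. Let $u\neq0$. The set $N(u,p)$ contains a set $E$ of $q$ points: the singletons if $d(p)=1$, and the tops $u'^\sharp$ of the other lower covers $u'$ if $d(p)=q+1$. If $d(p)=d(u)$, then $E=N(u,p)$.

Otherwise $[0,u]$ is a chain, with atom $a_0$, and $p\geq0^\sharp$. By Lemma~\ref{le:types}, the covers $p\vee c_a$ with $a\in K$ form a line. For $a\neq a_0$ they are new over $u$, since $[u,u\vee c_a]\cong[0,c_a]$. They are the remaining $q$ points of $N(u,p)$. They are not linked to $s$, because $p\vee c_{a_0}$ is inherited from a cover of $u$ outside $R(u)$.

In both cases the component of $s$ lies in $\{s\}\cup E$, so $w(p,s)\leq q$. Equality shows that this component is the line $\{s\}\cup E$, which does not depend on $u$.
\end{proof}

\begin{prop}\label{pr:building}
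$P$ is an ideal isomorphic to $Y(\Lambda)$, with $\Lambda$ as its set of one-row elements.
\end{prop}
\begin{proof}
We apply Lemma~\ref{le:extend}. Let $x=(M_1,M_2,\dots)$ have rank $n-1$. Its home covers in row $i\geq2$ correspond to the atoms of $[M_i,M_{i-1}]$.

The join-irreducibles of $Y(\Lambda)$ are the sequences $(J,\dots,J,0,\dots)$ with $J$ join-irreducible. So $x$ has at most one singleton cover outside $\Lambda$. It follows that no cover in a row $i\geq2$ is linked to a foreign cover.

Row $1$ is a component. For $x\in\Lambda$ this is Lemma~\ref{le:cone}. Otherwise row $1$ is inherited from a lower cover, with the correct lines. Every lower cover passes on at least one point of row $1$. So any further point linked to row $1$ is a singleton, and at least two would be needed.

Next suppose that a thick line meets several rows, the first being row $i\geq2$. Then it is primitive. A lower cover in row $i-1$ passes on all covers in rows beyond $i$. So the line has exactly one point $z'$ beyond row $i$, and at least two in row $i$. Let $z$ be one of the latter, given by an atom $N$ of $[M_i,M_{i-1}]$. Lowering $M_{i-1}$ to a coatom above $N$ gives a lower cover from which both $z$ and $z'$ are inherited. This is a contradiction. So, at all elements of rank $n-1$, different rows are not linked.

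It remains to find the lines within a row $i\geq2$. If $[M_i,M_{i-1}]$ has length at least $3$, any two covers in row $i$ are inherited from a common lower cover, and their line is as in $Y(\Lambda)$. So we may suppose that $[M_i,M_{i-1}]$ is a line. Let $N$ be one of its points, and let $u,y,z$ be obtained from $x$ by replacing $(M_{i-1},M_i)$ with
$$(N,M_i),\qquad(N,N),\qquad(M_{i-1},N),$$
respectively. Then $x$ and $y$ are unlinked covers of $u$, their join is $z$, and
$$d(x)+d(y)-d(u)-d(z)=q-1.$$
Row $i-1$ of $y$ is inherited from $u$, so $g(y,x)=0$. By \eqref{eq:square}, $w(x,z)\geq q$. Hence the $q+1$ covers of $x$ in row $i$ form a line.
\end{proof}

\section{Interaction of the classes and proof of the main theorem}\label{sec:proof}
\begin{lem}\label{le:product}
Let $P_1,\dots,P_k$ be ideals of $L$ that are differential lattices, with degrees adding up to $t$. Suppose that no component of $\Gamma(0)$ meets two of them. Then $L\cong P_1\times\dots\times P_k$.
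\end{lem}
\begin{proof}
If $x\wedge y=0$, the socle of $[0,x\vee y]$ is the join of the socles of $[0,x]$ and $[0,y]$, by the inequality preceding Lemma~\ref{le:balanced}. So the ideals are independent, and the join map embeds their product in $L$, preserving rank. Both lattices are $t$-differential. Hence, if the map is onto in ranks at most $n$, it is onto in rank $n+1$.
\end{proof}

Let $J$ be an ideal of $L$, and let $\pi(x)$ be the largest element of $J$ below $x$. For $M=\pi(x)$ and $M\leq M'\in J$, modularity gives
\begin{equation}\label{eq:pi}
[x,x\vee M']\cong[M,M'],\qquad[M,x]\cong[M',x\vee M'],\qquad\pi(x\vee M')=M'.
\end{equation}
The covers $x\vee M'$ with $M\lessdot M'\in J$ are the \emph{$J$-covers} of $x$. They form a subspace. Call $x$ \emph{bad} for $J$ if one of its $J$-covers is linked to a cover that is not a $J$-cover.

\begin{prop}\label{pr:peel}
Let $\Theta$ be the ideal of a half-tree class of size $\rho$. Then $L\cong\Theta\ltimes\bar L$, where $\bar L$ is a $t$-differential lattice with a height function of degree $\rho$. Under this isomorphism $\pi$ is the first projection.
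\end{prop}
\begin{proof}
{\bf Step 1}. \emph{No element is bad for $\Theta$.} Let $x$ be bad, and put $M=\pi(x)$.

Suppose that $\val(M)\geq3$. The $\Theta$-covers of $x$ form a thick line, properly contained in a component $C$ of order $\val(M)-1$. For each $\Theta$-cover $x'$, the quotient $C/x'$ is thick and contains exactly one $\Theta$-cover of $x'$. So $x'$ is bad. If $\val(\pi(x'))\geq3$, it must equal $\val(M)$, since a component has only one order. For $\rho\geq3$ this is absurd, because both valences occur above $M$.

So $\rho=2$. Suppose that $\val(M)=2$. Let $z,z'$ be the two $\Theta$-covers, with $w=w(x,z)\geq w(x,z')$. They are unlinked, and $w\geq2$. The copy at $z'$ of the component of $z$ contains exactly one of the three collinear $\Theta$-covers of $z'$. So $z'$ is bad, and the copy grows. Hence $2w\leq|N(x,z')|$, and \eqref{eq:edge} gives
\begin{equation}\label{eq:jump}
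d(z')\geq d(x)+2.
\end{equation}

Now choose a bad element $x_0$ for which $\nu(x_0)=|x_0|-|\pi(x_0)|$ is least. Moving through bad elements as above, we reach bad elements $x=x_0\vee o_a$ with $a$ arbitrarily large.

Consider $X=x_0\vee M'$, where all lower covers of $M'\in\Theta$ are above $\pi(x_0)$. By \eqref{eq:pi}, the number of lower covers of $X$ that are above $M'$ does not depend on $M'$. The map $u\mapsto u\wedge M'$ sends the other lower covers onto the lower covers of $M'$. This map is injective: if $u\neq u'$ had the same image, then $u\wedge u'$ would be bad, with a smaller value of $\nu$. So $d(X)-d(M')$ is constant. For large $a$ this gives $d(z')-d(x)=3-2=1$, contrary to \eqref{eq:jump}.

{\bf Step 2}. By Step 1, the function $|\pi(\cdot)|$ satisfies the modular identity on any two covers of a common element. It therefore satisfies it on all pairs. So $\pi$ is a lattice homomorphism, and $\nu$ also satisfies the modular identity.

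For $M\leq M'$, the map $x\mapsto x\vee M'$ embeds $\pi^{-1}(M)$ as an ideal of $\pi^{-1}(M')$. Let $\bar L$ be the union of these lattices. It is modular, with rank function $\nu$, and $L$ embeds in $\Theta\times\bar L$.

For $y\in\bar L$, the set of $M$ with $(M,y)\in L$ is an up-set. It is closed under meets, by the modular identity for $\nu$. So it has a least element $\phi(y)$, and
$$L=\{(M,y):\ \phi(y)\leq M\}.$$
The map $\phi$ preserves joins, and $\phi(0)=o_0$.

Suppose that $\phi(y)=o_a$, and let $M\geq o_a$. By \eqref{eq:lower}, the differential condition at $(M,y)$ reads
$$\#\{y'\gtrdot y:\ \phi(y')\leq M\}=d(y)+t-\rho\,\delta_{\fl M,a}.$$
So $y$ has $d(y)+t$ covers $y'$, and all of them satisfy $o_a\leq\phi(y')\leq o_{a+1}$. The count is the same for $M=o_a$ and for the covers of $o_a$. Hence exactly $\rho$ covers have $\phi(y')=o_{a+1}$, and the others have $\phi(y')=o_a$. By induction $\phi(y)=o_{h(y)}$ for a height function $h$ of degree $\rho$.
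\end{proof}

\begin{prop}\label{pr:height}
Let $h$ be a height function of degree $\rho\geq2$ on a differential lattice $L$. Then one of the following holds.
\begin{enumerate}
\item[(i)] The raising atoms form a half-tree class, and $h(x)=\ce{\pi(x)}$, where $\pi$ is the projection to its ideal $\Theta$.
\item[(ii)] $L\cong Y(\Lambda)\times E$, where $\Lambda$ is a cone of type $(q,m)$ with $q^{m-1}=\rho$, and $E$ is differential or trivial. The function $h$ depends only on the first row, and it is a height function of degree $\rho$ on $\Lambda$.
\end{enumerate}
\end{prop}
\begin{proof}
The covers of $x$ that are not raising form a subspace. So a component of weight $w$ that contains a raising cover contains at least $w$ of them. If $y$ is a raising cover of $x$, then the raising covers of $y$ lie in $N(x,y)$.

In particular, a raising atom of weight $w$ satisfies $w\leq\rho\leq w+1$. If it is isolated, then $\rho=2$, and the other raising atom is isolated too. So there are two cases.

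{\bf Case (i)}: the raising atoms form a full line $[0,s]$. Then $h(s)=1$, and all $\rho$ singleton covers of each raising atom $a$ are raising. They give $\sum_aB_a$ raising covers of $s$, so each $B_a$ equals $1$. Thus these atoms form a class of Fibonacci type. If it gave $Z(\rho)$, the line $\Omega(s)$ would contain at least $2\rho-1$ raising covers. So it is a half-tree class.

Assume that $h=\ce{\pi(\cdot)}$ in ranks at most $n$. Let $|x|=n\geq1$ and $\pi(x)=(v,a)$. It suffices to show that the $\rho$ covers $x\vee(vc,a)$ are raising, since then the others raise neither function.

If $x\notin\Theta$, then $(vc,a)$ has rank at most $n$, and we are done. If $x\in\Theta$ and $a\geq1$, then $(vc,a)$ is above $(vcc,a-1)$, which has rank $n$ and height $h(x)+1$. If $x=(v,0)$, then $x$ is a raising cover of $(v^-,0)$, and its only new covers are the $\rho$ elements $(vc,0)$.

{\bf Case (ii)}: the raising atoms form the complement of a nonempty hyperplane in a thick component $K$ of weight $\rho$. Suppose that $K$ is of Fibonacci type. For an atom $b$ in the hyperplane, $\Omega(b)$ is then a line with $\rho+2$ points, one of which is raising. It has at least $\rho+1$ raising points, which is impossible. So $P_K\cong Y(\Lambda)$ with $q^{m-1}=\rho$.

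We claim that every $M\in\Lambda$ has a raising cover in $\Lambda$. If a lower cover of $M$ has the same height, this follows by induction, by taking a join. Otherwise $M\neq0$ is join-irreducible and its $\rho$ raising covers are singletons. At most one of them is outside $\Lambda$. This proves the claim.

As $R(M)$ has weight $\rho$, it contains all the raising covers of $M$. Let $\pi$ be the projection to $\Lambda$. By induction on the rank, $h(x)=h(\pi(x))$, and the raising covers of $x$ are $\Lambda$-covers. Their component has weight at most $\rho$, so no element is bad for $\Lambda$.

Consequently $E=\pi^{-1}(0)$ contains the join of any two of its elements with a common lower cover, and so it is an ideal. Each of its elements has exactly $|K|$ covers outside $E$. Lemma~\ref{le:product} gives $L\cong P_K\times E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
We use induction on $t$. If $L$ has no half-tree class, it is a product of lattices from families (1) and (2), by Propositions \ref{pr:fib} and \ref{pr:building} and Lemma~\ref{le:product}.

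Otherwise fix a half-tree class. Proposition~\ref{pr:peel} gives $L=L_1\cong\Theta\ltimes L_2$. Apply Proposition~\ref{pr:height} to $L_2$. In case (i) we get $L_2\cong\Theta\ltimes L_3$, with the height function $(M,y)\mapsto\ce M$, and we repeat the argument with $L_3$.

If case (ii) occurs for $L_{j+1}$, then $L\cong H_j(\Lambda,h)\times E$.

If it never occurs, the ideals $\{y\in L_i: h(y)=0\}$ with $i\geq2$ are all identified with one lattice $E$. An element of $L$ has coordinates $M_1,M_2,\dots$ in $\Theta$, with $\ce{M_{i+1}}\leq\fl{M_i}$. They are eventually $0$, since the rank is finite. The remaining coordinate is then an arbitrary element of $E$. Hence $L\cong H(\rho)\times E$.

In both cases $E$ is trivial or differential of smaller degree, and the induction is complete.

The lattices of the list are differential by Proposition~\ref{pr:families} and \cite{St}. The classes of a product are the classes of its factors. The lattices in families (1)--(3) have a single class, so they are indecomposable. They are told apart by Propositions \ref{pr:fib} and \ref{pr:building}, and the ideal $\Lambda$ of Lemma~\ref{le:cone} is canonical.

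The lattice $H_j(\Lambda,h)$ has two classes, exactly one of which is a half-tree class. The above procedure is canonical, and for this lattice it returns $j$ and $(\Lambda,h)$. For a product of two lattices with one class each, it would never stop. So $H_j(\Lambda,h)$ is indecomposable and determines its parameters.

Finally, the factors are unique by Hashimoto's theorem \cite{Ha} that any two direct decompositions of a connected poset have a common refinement.
\end{proof}

\section{Explicit formulas for the rank sizes}
Write $\Phi_L=\sum_{x\in L}X^{|x|}$.

\begin{thm}\label{th:gf}
We have
\begin{align*}
\Phi_{Y(\Lambda)}&=\prod_{k\geq1}\prod_{i=0}^{m-1}\frac1{1-q^iX^k},\qquad
\Phi_{H(\rho)}=\prod_{k\geq1}\frac1{(1-\rho X^{2k-1})(1-X^{2k})},\\
\Phi_{H_j(\Lambda,h)}&=\Phi_{Y(\Lambda)}\prod_{k=1}^{j}\frac{1-q^{m-1}X^{2k}}{1-X^{2k}}.
\end{align*}
\end{thm}
\begin{proof}
Let $\mu$ be the M\"obius function of $\Lambda$. It vanishes at $(M,N)$ unless $N\leq M^*$. Hence
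$$\sum_{N\geq M}\mu(M,N)X^{|N|-|M|}U^{h(N)-h(M)}=(1-q^{m-1}UX)\prod_{i=0}^{m-2}(1-q^iX),$$
where we put $U=1$ if no height function is given. The right side does not depend on $M$. So the same sum without $\mu$ is its reciprocal, say $\zeta(X,U)$.

Let $\Phi_L(X,U)$ record both rank and height. The rank of a sequence in $Y(\Lambda)$ is $\sum_kk(|M_k|-|M_{k+1}|)$, so $\Phi_{Y(\Lambda)}(X,U)=\prod_k\zeta(X^k,U)$. By the definition of $\Theta\ltimes L$,
$$\Phi_{\Theta\ltimes L}(X,U)=\frac{\Phi_L(X,X^2U)}{(1-\rho XU)(1-X^2U)}.$$
Iterating $j$ times gives the third formula. The second follows from $H(\rho)\cong\Theta\ltimes H(\rho)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:growth}]
By Theorem~\ref{th:main}, it suffices to treat a lattice $L$ of the list. We show that $\Phi_L=\prod_n(1-X^n)^{-e_n}$ with $e_n\geq t$ for all $n$. This suffices, since $Y^t$ has $e_n=t$.

By the factorization into Lyndon words, $1/(1-cX)$ has $e_1=c$ and $e_n\geq c-1$ for $n\geq2$. Likewise $\Phi_{Z(\rho)}=1/(1-\rho X-X^2)$ has $e_n\geq\rho$ for all $n$.

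For $Y(\Lambda)$, the factors with $k=n$ contribute $[m]_q$ to $e_n$. For $H(\rho)$, the factor $1/(1-\rho X)$ contributes $\rho$ to $e_1$ and at least $\rho-1$ to every other $e_n$. For each $n\geq2$ another factor contributes at least $1$. For $H_j(\Lambda,h)$ the same argument gives $\rho=q^{m-1}$, and the factors with $i\leq m-2$ add $[m-1]_q$.

Finally, if $L\neq Y$, then $\Phi_L$ dominates $1/(1-X-X^2)$ or $1/(1-2X)$ coefficientwise. So its coefficients grow exponentially.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bi} G. Birkhoff, \emph{Lattice Theory}, 3rd ed., Amer. Math. Soc., 1967.
\bibitem{By} P. Byrnes, \emph{Structural aspects of differential posets}, Ph.D. thesis, University of Minnesota, 2012.
\bibitem{Dai} X. Dai, W. Deng, Y. Shi, T. Wu and Y. Yang, \emph{An explicit counterexample to Stanley's rankwise lower-bound conjecture for differential posets}, arXiv:2607.22988.
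\bibitem{DHX} P.-O. Dehaye, G.-N. Han and H. Xiong, \emph{Difference operators for partitions under the Littlewood decomposition}, arXiv:1511.02804.
\bibitem{Fo} S. Fomin, \emph{Duality of graded graphs}, J. Algebraic Combin. 3 (1994), 357--404.
\bibitem{Ha} J. Hashimoto, \emph{On direct product decomposition of partially ordered sets}, Ann. of Math. 54 (1951), 315--318.
\bibitem{Hi} H. Hirai, \emph{Uniform modular lattices and affine buildings}, arXiv:1801.00240.
\bibitem{Ma} I. G. Macdonald, \emph{Symmetric Functions and Hall Polynomials}, 2nd ed., Oxford University Press, 1995.
\bibitem{Re} F. Regonati, \emph{Whitney numbers of the second kind of finite modular lattices}, J. Combin. Theory Ser. A 60 (1992), 34--49.
\bibitem{Ro} M. A. Ronan, \emph{A construction of buildings with no rank 3 residues of spherical type}, in: Buildings and the Geometry of Diagrams, Lecture Notes in Math. 1181, Springer, 1986.
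\bibitem{St} R. P. Stanley, \emph{Differential posets}, J. Amer. Math. Soc. 1 (1988), 919--961.
\bibitem{SZ} R. P. Stanley and F. Zanello, \emph{On the rank function of a differential poset}, Electron. J. Combin. 19(2) (2012), P13.
\bibitem{Wo} D. R. Worley, \emph{On the combinatorics of tableaux -- Classification of lattices underlying Schensted correspondences}, arXiv:2511.07611.
\end{thebibliography}
\end{document}
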